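\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks,citecolor=cyan]{hyperref}

\def\bC{{\mathbb{C}}}
\def\R{{\mathbb{R}}}
\def\cH{{\mathscr{H}}}
\def\cD{{\mathscr{D}}}
\def\ve{\varepsilon}
\def\lec{\lesssim}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Dimension of pluriharmonic measure]{The dimension of pluriharmonic measure in $\bC^{n}$ is at most $2n-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Monge--Amp\`ere equilibrium measure of any non-pluripolar compact set in $\bC^{n}$ is carried by a rectifiable set of $\sigma$-finite $(2n-1)$-dimensional Hausdorff measure, which settles a conjecture of Binder and DeMarco.
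\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

This note concerns the size of the sets that carry the equilibrium measure of a compact set $K\subseteq \bC^{n}$. Write psh for plurisubharmonic, and let
\[
V_{K}=\sup\{v: v \mbox{ is psh in }\bC^{n},\;\; v\leq \log^{+}|z|+O(1),\;\; v\leq 0\mbox{ on }K\}.
\]
If $K$ is not pluripolar, the upper semicontinuous regularization $V_{K}^{*}$ is psh and locally bounded. The {\it equilibrium} or {\it pluriharmonic measure} of $K$ is its Monge--Amp\`ere measure in the sense of Bedford and Taylor,
\[
\mu_{K}=(dd^{c}V_{K}^{*})^{n}.
\]
We write $\dim \mu_{K}$ for the least Hausdorff dimension of a Borel set of full measure.

When $n=1$, $\mu_{K}$ is harmonic measure with pole at infinity. Makarov showed that its dimension is $1$ if $K$ is a continuum \cite{Mak85}, and Jones and Wolff showed that it is at most $1$ for every $K$ \cite{JW88}. Wolff then proved that $\mu_{K}$ always lives on a set of $\sigma$-finite length \cite{Wol93}. For harmonic measure in $\R^{m}$ with $m\geq 3$, the corresponding bound $m-1$ is false \cite{Wol95}. What survives is Bourgain's bound $m-b_{m}$ with $b_{m}>0$ \cite{Bou87} (see \cite{ABG26,Gap26,Uni26} for recent progress on $b_{m}$). These results do not apply to $\mu_{K}$ when $n\geq 2$: already for the bidisc, $\mu_{K}$ and harmonic measure are mutually singular.

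Binder and DeMarco conjectured that the Jones--Wolff theorem does extend to several complex variables, that is, $\dim\mu_{K}\leq 2n-1$ \cite{BD03}. They proved this when $K$ is the filled Julia set of a regular polynomial endomorphism, using the estimates for Lyapunov exponents of Briend and Duval \cite{BrD99} and of Bedford and Jonsson \cite{BJ00}. Further dimension estimates for invariant measures were found by Dinh and Dupont \cite{DD04} and by Dupont \cite{Dup11}. All of these rely on an underlying dynamical system. For a general compact set and $n\geq 2$, we are not aware of any earlier bound below the trivial one, $2n$.

We prove the conjecture in the stronger form given by Wolff in the plane. Call a set {\it $s$-rectifiable} if $\cH^{s}$-almost all of it is covered by countably many $s$-dimensional Lipschitz graphs.

\begin{maintheorem}
Let $n\geq 1$, $s=2n-1$, and let $K\subseteq \bC^{n}$ be compact and not pluripolar.
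\begin{enumerate}
\item[(a)] There is an $s$-rectifiable Borel set $\Sigma$ of $\sigma$-finite $\cH^{s}$-measure so that $\mu_{K}(\Sigma^{c})=0$. In particular, $\dim\mu_{K}\leq 2n-1$.
\item[(b)] Let $\Omega$ be the unbounded component of $K^{c}$. Suppose there are $C_{1},\beta>0$ so that, for all $x\in\partial\Omega$, $0<r<\diam\partial\Omega$, and all real affine hyperplanes $P$,
\begin{equation}\label{e:adr}
C_{1}^{-1}r^{s}\leq \cH^{s}(\partial\Omega\cap B(x,r))\leq C_{1}r^{s}
\end{equation}
and
\begin{equation}\label{e:nonflat}
\sup_{y\in \partial\Omega\cap B(x,r)}\dist(y,P)+\sup_{y\in P\cap B(x,r)}\dist(y,\partial\Omega)\geq \beta r.
\end{equation}
Then $\dim\mu_{K}\leq 2n-1-\tau$ for some $\tau=\tau(n,C_{1},\beta)>0$.
\end{enumerate}
\end{maintheorem}

The exponent in (a) is sharp, since the equilibrium measure of a ball is normalized surface measure on the sphere. Part (a) assumes no regularity of $K$, and $V_{K}^{*}$ may be discontinuous. The proof does not use the theorems of Jones and Wolff, so for $n=1$ it gives another proof of them.

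The Main Theorem comes from the following local statement, which is a Hopf lemma valid almost everywhere for the Monge--Amp\`ere measure.

\begin{theorem}\label{t:hopf}
Let $u\geq 0$ be psh in an open set $U\subseteq\bC^{n}$. Then for $(dd^{c}u)^{n}$-almost every $x\in U$ with $u(x)=0$,
\[
\limsup_{r\rightarrow 0}\frac{1}{r}\sup_{B(x,r)}u>0.
\]
\end{theorem}

As a result, the conclusion of (a) holds for the restriction of $(dd^{c}u)^{n}$ to $\{u=0\}$ for any such $u$, and so for relative equilibrium measures too. In Section \ref{s:dyn} we deduce that the largest Lyapunov exponent of a regular polynomial endomorphism of degree $q$ is at least $\log q$. We also give an elementary counterexample there to the second conjecture in \cite{BD03}, an exact formula for the dimension in terms of the exponents.

The proof has some features in common with Azzam's work on dimension drop for harmonic measure \cite{Azz20}, where the dimension is estimated by showing that the density of the measure cannot stay under control. In codimension less than one, he detects this at a point where a ball touches the boundary, since the Green function grows at least linearly there. In codimension one, he passes to a limit and uses the rectifiability theorem of \cite{AHM16}. The gains are then added up over the scales with a square-root sum that goes back to Bourgain.

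For $\mu_{K}$ there is no Harnack inequality or Markov property, so a single touching point says nothing about the measure near it. Our argument instead makes all of the measure sit at touching points. If $u$ grows sublinearly away from a compact set $E$, we replace it with the largest psh function $w$ below a suitable function of $\dist(\cdot,E)$. This can only increase the mass on $E$. The measure $(dd^{c}w)^{n}$ lives where $w$ meets the obstacle, and at such a point $z$ the ball centered at $z$ that touches $E$ determines $\nabla w(z)$ and bounds $\Delta w(z)$. That is exactly what is needed to bound $\int\log|\nabla w|\,(dd^{c}w)^{n}$ from below, and this bound leaves no mass on $E$. The rectifiability argument and the square-root sums of \cite{Azz20} then give the rest of the Main Theorem.

The integral of the logarithm of the gradient is the basic tool of Carleson \cite{Car85} and of Jones and Wolff \cite{JW88} in the plane. Our pointwise computation is of the kind used in gradient estimates for the Monge--Amp\`ere equation, see B{\l}ocki \cite{Blo09}. The way we obtain regularity of envelopes is due to Bedford and Taylor \cite{BT76}, see also Berman \cite{Ber09}.

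By Makarov's theorem, \eqref{e:adr} cannot be removed from (b) when $n=1$. We leave open whether it can be removed when $n\geq 2$.

\section{Preliminaries}

Throughout, $s=2n-1$, balls $B(x,r)$ are open, and integrals with no measure indicated are taken with respect to Lebesgue measure on $\bC^{n}=\R^{2n}$. We write $a\lec b$ if $a\leq Cb$, where $C$ depends only on $n$ unless stated otherwise. For a function $u\geq 0$ and a Radon measure $\nu$, set
\[
\Lambda u(x)=\limsup_{r\rightarrow 0}\frac{1}{r}\sup_{B(x,r)}u,\qquad \Theta^{*}(\nu,x)=\limsup_{r\rightarrow 0}\frac{\nu(B(x,r))}{r^{s}}.
\]
Both are Borel functions of $x$. By \cite[Theorem 6.9]{Mat95}, for Borel sets $S$ and $t>0$,
\begin{equation}\label{e:density}
\Theta^{*}(\nu,\cdot)\geq t \mbox{ on }S\quad\Longrightarrow\quad \cH^{s}(S)\lec t^{-1}\nu(S).
\end{equation}

We write $\MA(u)=(dd^{c}u)^{n}$, normalized so that $\mu_{K}$ is a probability measure. Subscripts denote complex derivatives, so $w_{i}=\partial w/\partial z_{i}$ and $w_{\bar j}=\partial w/\partial \bar z_{j}$, and we put $\partial w=(w_{1},\dots,w_{n})$. For a psh function $w\in C^{1,1}_{loc}$, let
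\[
H=(w_{i\bar j}),\qquad D=\det H,\qquad A=(A^{ij})=\mbox{the cofactor matrix of }H,
\]
with $A=1$ if $n=1$. These are defined almost everywhere, and $H$ and $A$ are Hermitian and positive semidefinite. Note that $|\nabla w|^{2}=4|\partial w|^{2}$ and $\Delta w=4\tr H$.

We need the following standard facts, for which see \cite{BT76,BT82} or \cite{Kli91}.

\begin{lemma}\label{l:BT}
\
\begin{enumerate}
\item If locally bounded psh functions converge locally uniformly, then their Monge--Amp\`ere measures converge weakly.
\item If $w\in C^{1,1}_{loc}$ is psh, then $\MA(w)$ has density $c_{n}D$, where $c_{n}>0$. If also $|w|\leq M$ on $B(0,R+1)$, then by the Chern--Levine--Nirenberg inequalities,
\[
\int_{B(0,R)}(D+\tr A)\leq C(n,M,R).
\]
\item If $w$ is continuous and psh in $\bC^{n}$ and $B$ is a ball, there is a continuous psh function $\tilde w\geq w$ that equals $w$ off $B$ and has $\MA(\tilde w)=0$ in $B$.
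\item If $K$ is compact and not pluripolar, then $\{V_{K}<V_{K}^{*}\}$ is pluripolar, hence polar, and $\mu_{K}$ is carried by $K\cap \{V_{K}^{*}=0\}$.
\end{enumerate}
\end{lemma}

The next two lemmas turn linear growth into positive density.

\begin{lemma}\label{l:jensen}
Let $u\geq 0$ be subharmonic near $x$. If $u(x)=0$ and $\Lambda u(x)>0$, then $\Theta^{*}(\Delta u,x)>0$.
\end{lemma}

\begin{proof}
Let $m(r)$ be the mean of $u$ over $\partial B(x,r)$. Since $u\geq 0$, comparison with the Poisson integral gives $\sup_{B(x,r/2)}u\lec m(r)$. Since $u(x)=0$, Jensen's formula gives
\[
m(r)=c\int_{0}^{r}\frac{\Delta u(B(x,t))}{t^{s}}\,dt .
\]
If $\Theta^{*}(\Delta u,x)=0$, this is $o(r)$, and so $\Lambda u(x)=0$.
\end{proof}

Let $\Omega\subseteq\R^{2n}$ be a domain with compact non-polar boundary, and let $\omega$ and $g$ be its harmonic measure and Green function with pole $p\in\Omega$. Then $g$ extends to a nonnegative subharmonic function on $\R^{2n}\setminus\{p\}$, where $\Delta g$ is a constant multiple of $\omega$. The extension vanishes on $\Omega^{c}$ except at the irregular boundary points, which form a polar set. Polar sets have $\cH^{s}$-measure zero. See \cite{AG01} for these facts.

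\begin{lemma}\label{l:compare}
With $\Omega$, $\omega$ and $g$ as above, let $W$ be a bounded open set with $\partial W\subseteq \Omega$ and $p\notin\overline{W}$. Let $u\geq 0$ be subharmonic near $\overline{W}$ and vanish on $W\setminus\Omega$ outside a polar set. Then $\Theta^{*}(\omega,x)>0$ for every $x\in W$ with $g(x)=0$ and $\Lambda u(x)>0$.
\end{lemma}

\begin{proof}
Since $g$ is positive and continuous on $\partial W$, there is $C$ so that $u\leq Cg$ there. The function $u-Cg$ is subharmonic and bounded above in $W\cap\Omega$. As $u$ is upper semicontinuous, the upper limit of $u-Cg$ is at most $0$ at every boundary point of $W\cap \Omega$ outside a polar set. The extended maximum principle gives $u\leq Cg$ in $W\cap \Omega$. Hence $u\leq Cg$ almost everywhere in $W$, and then everywhere, because both sides are subharmonic. So $\Lambda g(x)>0$, and Lemma \ref{l:jensen} applies to $g$.
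\end{proof}

\section{The logarithm of the gradient}

For $w$ and $A$ as above, set
\[
Lf=\sum_{i,j}A^{ij}f_{i\bar j},\qquad \langle \xi,\zeta\rangle=\sum_{i,j}A^{ij}\xi_{i}\overline{\zeta_{j}},\qquad \|\xi\|^{2}=\langle\xi,\xi\rangle .
\]
The following lemma takes the place of the fact that $\log|\nabla h|$ is subharmonic when $h$ is harmonic in the plane.

\begin{lemma}\label{l:log}
Let $w\geq 0$ be a psh function in $C^{1,1}_{loc}(\bC^{n})$, let $0\leq\eta\in C_{c}^{\infty}(\bC^{n})$, and let $\gamma=|\partial w|^{2}+\ve$ where $\ve>0$. Then
\begin{equation}\label{e:log}
n\int \eta D\log\frac{1}{\gamma}\leq \int \eta D\Big(2+\frac{w\tr H}{\gamma}\Big)+\mathcal{R},
\end{equation}
where
\[
\mathcal{R}=\int \big(2\re\langle\partial\eta,\partial w\rangle+wL\eta\big)\log\gamma+2\re\int \frac{wD}{\gamma}\sum_{k}\eta_{k}w_{\bar k}.
\]
\end{lemma}

\begin{proof}
Each integrand is a continuous function of the point and of the derivatives of $w$ of order at most two. The mollifications of $w$ are nonnegative and psh, and these derivatives converge almost everywhere and locally boundedly. So we may assume $w$ is smooth.

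The cofactors satisfy
\begin{equation}\label{e:cof}
\sum_{j}A^{ij}w_{k\bar j}=D\delta_{ik},\qquad Lw=nD,\qquad Lw_{k}=D_{k}.
\end{equation}
They also satisfy $\sum_{i}(A^{ij})_{i}=0$ and $\sum_{j}(A^{ij})_{\bar j}=0$, since $(dd^{c}w)^{n-1}$ is closed. Hence $L$ is formally self-adjoint.

Let $N=\sum_{k}\|\partial w_{k}\|^{2}$. Applying $L$ to $\gamma=\ve+\sum_{k}w_{k}w_{\bar k}$ and using \eqref{e:cof}, we get
\begin{align}
L\gamma&=2\re\sum_{k}D_{k}w_{\bar k}+\sum_{i,j,k}A^{ij}\big(w_{ki}w_{\bar k\bar j}+w_{k\bar j}w_{i\bar k}\big)\notag\\
&=2\re\sum_{k}D_{k}w_{\bar k}+N+D\tr H. \label{e:Lgamma}
\end{align}
Next, $\partial\gamma=X+Y$, where
\[
X=\sum_{k}w_{\bar k}\,\partial w_{k},\qquad Y=\Big(\sum_{k}w_{k}w_{i\bar k}\Big)_{i=1}^{n}.
\]
The Cauchy--Schwarz inequality gives $\|X\|^{2}\leq \gamma N$. By \eqref{e:cof}, $\langle\xi,Y\rangle=D\sum_{k}\xi_{k}w_{\bar k}$ for every $\xi\in\bC^{n}$. Therefore
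\begin{equation}\label{e:dgamma}
\|\partial\gamma\|^{2}=\|X\|^{2}+2\re\langle\partial\gamma,Y\rangle-\|Y\|^{2}\leq \gamma N+2D\re\sum_{k}\gamma_{k}w_{\bar k}.
\end{equation}
When we combine \eqref{e:Lgamma} and \eqref{e:dgamma}, the terms with $N$ cancel:
\begin{align*}
L\log\gamma=\frac{L\gamma}{\gamma}-\frac{\|\partial\gamma\|^{2}}{\gamma^{2}}
&\geq 2\re\sum_{k}\Big(\frac{D_{k}w_{\bar k}}{\gamma}-\frac{D\gamma_{k}w_{\bar k}}{\gamma^{2}}\Big)+\frac{D\tr H}{\gamma}\\
&=2\re\sum_{k}\Big(\frac{Dw_{\bar k}}{\gamma}\Big)_{k}-\frac{D\tr H}{\gamma}.
\end{align*}
Multiply by $\eta w\geq 0$ and integrate by parts on both sides:
\[
\int L(\eta w)\log\gamma\geq -2\re\int\frac{D}{\gamma}\sum_{k}(\eta w)_{k}w_{\bar k}-\int \eta D\,\frac{w\tr H}{\gamma}.
\]
Since $L(\eta w)=n\eta D+2\re\langle\partial\eta,\partial w\rangle+wL\eta$ and $|\partial w|^{2}\leq\gamma$, this implies \eqref{e:log}.
\end{proof}

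\section{Sublinear growth implies zero mass}

To use Lemma \ref{l:log}, we need $w\tr H\lec|\partial w|^{2}$, but only where $D>0$. We now construct functions with this property.

Fix a nonempty compact set $E\subseteq B(0,1)$ and let $\rho(z)=\dist(z,E)$. By a {\it modulus} we mean a continuous concave function $\theta:[0,\infty)\rightarrow[0,1]$ with $\theta(0)=0$. Then $\theta(t)$ is nondecreasing and $\theta(t)/t$ is nonincreasing. Given a modulus, define
\begin{equation}\label{e:obstacle}
\phi(r)=r^{2}+\int_{0}^{r}\theta(t)\,dt,\qquad \psi=\phi\circ\rho,
\end{equation}
and
\begin{equation}\label{e:envelope}
w=\sup\{v: v\mbox{ is psh in }\bC^{n}\mbox{ and }v\leq\psi\}.
\end{equation}
As $\psi$ is continuous, $w^{*}\leq\psi$, so $w=w^{*}$ is psh. The convex function $(|z|-1)_{+}^{2}$ is a competitor in \eqref{e:envelope}, and so
\begin{equation}\label{e:size}
(|z|-1)_{+}^{2}\leq w(z)\leq\psi(z)\leq (|z|+2)^{2}.
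\end{equation}

\begin{lemma}\label{l:touch}
Suppose $\theta(t)/t$ is bounded. Then $w\in C^{1,1}_{loc}(\bC^{n})$, and at almost every point where $D>0$,
\begin{equation}\label{e:touch}
|\nabla w|=\phi'(\rho)\quad\mbox{ and }\quad w\tr H\leq 2n|\partial w|^{2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $b=\sup_{t>0}\phi'(t)/(2t)<\infty$. Given $z_{0}$, let $t=\rho(z_{0})$ and let $x$ be a point where the closed ball of radius $t$ about $z_{0}$ touches $E$. Put $a=\phi'(t)/(2t)$ if $t>0$ and $a=b$ if $t=0$. Since $\phi'(r)/r$ is nonincreasing, $\phi(r)\leq\phi(t)+a(r^{2}-t^{2})$ for all $r\geq 0$. Hence
\begin{equation}\label{e:parab}
\psi(z)\leq \phi(|z-x|)\leq\psi(z_{0})+a(|z-x|^{2}-t^{2})\quad\mbox{ for all }z,
\end{equation}
with equality at $z=z_{0}$.

Since $a\leq b$ and $z_{0}$ is arbitrary, \eqref{e:parab} gives
\[
\frac{\psi(z+h)+\psi(z-h)}{2}-b|h|^{2}\leq \psi(z)\quad\mbox{ for all }z,h\in\bC^{n}.
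\]
Thus, for fixed $h$, the psh function $\frac{1}{2}(w(\cdot+h)+w(\cdot-h))-b|h|^{2}$ is at most $\psi$, and so at most $w$. It follows that the real Hessian of any mollification of $w$ has eigenvalues at most $2b$. Their sum is nonnegative, so they are also at least $-4nb$. The mollifications converge pointwise to $w$, and hence $w\in C^{1,1}_{loc}$.

Suppose $w(z_{0})<\psi(z_{0})$, and take a ball $B$ about $z_{0}$ with $\sup_{B}w<\inf_{B}\psi$. By the maximum principle, the function $\tilde w$ of Lemma \ref{l:BT}(3) is at most $\psi$. So $\tilde w=w$, and $\MA(w)=0$ in $B$. Thus $D=0$ almost everywhere on $\{w<\psi\}$.

It remains to check \eqref{e:touch} at a point $z_{0}$ where $w=\psi$ and $w$ is twice differentiable. There the paraboloid in \eqref{e:parab} touches $w$ from above, so
\[
|\nabla w(z_{0})|=2at=\phi'(t)\quad\mbox{ and }\quad \Delta w(z_{0})\leq 4na .
\]
Also, $w(z_{0})=\phi(t)\leq t\phi'(t)$. Therefore $w\Delta w\leq 4nat\phi'(t)=2n|\nabla w|^{2}$ at $z_{0}$.
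\end{proof}

The next lemma will control the term $\mathcal{R}$. Its bounds do not depend on the constant $b$ above.

\begin{lemma}\label{l:far}
Suppose $\theta(t)/t$ is bounded. Then $|\nabla w|\leq w+3$ everywhere, and $|\nabla w(z)|\geq 1$ for $|z|\geq 12$.
\end{lemma}

\begin{proof}
The function $\rho^{2}-|z|^{2}$ is an infimum of affine functions, so it is concave, and $\psi-\rho^{2}$ is $1$-Lipschitz. Hence, for $0<t<1$,
\[
t\psi(z+(1-t)h)+(1-t)\psi(z-th)\leq\psi(z)+t(1-t)(|h|^{2}+2|h|).
\]
As in the previous proof, $w$ inherits this inequality from $\psi$. Subtracting $w(z)$, dividing by $t$ and letting $t\rightarrow 0$, we obtain
\[
w(z+h)-w(z)\leq \nabla w(z)\cdot h+|h|^{2}+2|h|.
\]
Taking $h$ to be a unit vector opposite to $\nabla w(z)$ and using $w\geq 0$ gives the first claim. For the second, take $h=4z/|z|$. By \eqref{e:size},
\[
4|\nabla w(z)|+24\geq (|z|+3)^{2}-(|z|+2)^{2}=2|z|+5,
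\]
and the right side is at least $29$ if $|z|\geq 12$.
\end{proof}

\begin{lemma}\label{l:decay}
For any modulus $\theta$, the function $w$ is continuous, and if $\delta>0$ is such that $\phi'(\delta)<1$, then
\begin{equation}\label{e:decay}
\MA(w)(\{\rho<\delta\})\lec \frac{1}{\log (1/\phi'(\delta))}.
\end{equation}
In particular, $\MA(w)(E)=0$.
\end{lemma}

\begin{proof}
Assume first that $\theta(t)/t$ is bounded. We apply Lemma \ref{l:log} with $0<\ve<1$ and a fixed cutoff $0\leq \eta\leq 1$ that equals $1$ on $B(0,12)$ and is supported in $B(0,13)$. By \eqref{e:size} and Lemma \ref{l:BT}(2),
\begin{equation}\label{e:cln}
\int_{B(0,13)}(D+\tr A)\lec 1 .
\end{equation}
By \eqref{e:size} and Lemma \ref{l:far}, $w\lec 1$ and $\gamma\lec 1$ on $B(0,13)$. The integrands in $\mathcal{R}$ vanish unless $12\leq|z|\leq 13$, and there $\gamma\geq 1/4$. The entries of $A$ are bounded by $\tr A$, so \eqref{e:cln} gives $|\mathcal{R}|\lec 1$. By \eqref{e:touch}, the first term on the right of \eqref{e:log} is at most $(2+2n)\int\eta D\lec 1$. Since $\gamma\lec 1$ on the support of $\eta$, the negative part of $\eta D\log(1/\gamma)$ also has bounded integral. We conclude that
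\[
\int_{B(0,12)}D\log^{+}\frac{1}{\gamma}\lec 1.
\]
Now $\delta<1/2$, so $\{\rho<\delta\}\subseteq B(0,12)$. By \eqref{e:touch}, $\gamma\leq \phi'(\delta)^{2}+\ve$ at almost every point of this set where $D>0$. Letting $\ve\rightarrow 0$ proves \eqref{e:decay} in this case.

For a general modulus, let $\phi^{(j)}$ and $w^{(j)}$ be the functions associated with the modulus $\min\{\theta(t),jt\}$. This modulus agrees with $\theta$ for $t\geq 1/j$, so $\phi-1/j\leq\phi^{(j)}\leq\phi$, and hence $w-1/j\leq w^{(j)}\leq w$. Thus $w$ is continuous and $\MA(w^{(j)})\rightarrow\MA(w)$ weakly. The set $\{\rho<\delta\}$ is open and $(\phi^{(j)})'\leq\phi'$, so \eqref{e:decay} passes to the limit. The last claim follows since $\phi'(\delta)\rightarrow 0$ as $\delta\rightarrow 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hopf}]
Suppose the Borel set $Z=\{u=0\}\cap\{\Lambda u=0\}$ has positive $\MA(u)$-measure. After a translation and a dilation, we may assume that $\overline{B(0,3)}\subseteq U$ and $\MA(u)(Z\cap B(0,1))>0$. By Egorov's theorem, there is a compact set $E\subseteq Z\cap B(0,1)$ with $\MA(u)(E)>0$ on which $2^{k}\sup_{B(x,2^{-k})}u\rightarrow 0$ uniformly as $k\rightarrow\infty$. With $\rho=\dist(\cdot,E)$, this means that
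\begin{equation}\label{e:sublinear}
u(z)/\rho(z)\rightarrow 0\quad\mbox{ uniformly as }\rho(z)\rightarrow 0 .
\end{equation}

Choose $M$ with $M\log\frac{5}{4}>\sup_{B(0,3)}u$. Let $v=\max\{u,M\log(|z|/2)\}$ in $B(0,3)$ and $v=M\log(|z|/2)$ elsewhere. Then $v\geq 0$ is psh in $\bC^{n}$ and equals $u$ in $B(0,2)$. The function
\[
e(t)=\sup\{v(z)/\rho(z):0<\rho(z)\leq t\},\qquad e(0)=0,
\]
is nondecreasing and bounded, and it tends to $0$ at $0$ by \eqref{e:sublinear}. Multiplying $u$ and $v$ by a small constant, we may assume $e\leq 1/2$. The least concave majorant $\theta$ of $2e$ is then a modulus, and by concavity
\[
\int_{0}^{r}\theta(t)\,dt\geq \frac{r\theta(r)}{2}\geq re(r).
\]
Define $\psi$ and $w$ by \eqref{e:obstacle} and \eqref{e:envelope}. We have just shown that $v\leq\psi$, and so $v\leq w$.

It follows that the psh functions $\max\{v+\ve,w\}$ converge uniformly to $w$ as $\ve\rightarrow 0$. Since $v\geq 0$, each of them equals $v+\ve$ on $\{w<\ve\}$, which is an open set containing $E$. As $E$ is compact, Lemma \ref{l:BT}(1) gives
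\[
\MA(w)(E)\geq\limsup_{\ve\rightarrow 0}\MA(\max\{v+\ve,w\})(E)=\MA(u)(E)>0 .
\]
This contradicts Lemma \ref{l:decay}.
\end{proof}

\section{Proof of the Main Theorem}

Let $u=V_{K}^{*}$ and
\[
\Sigma=\{x: u(x)=0\mbox{ and }\Lambda u(x)>0\}.
\]
By Lemma \ref{l:BT}(4) and Theorem \ref{t:hopf}, $\mu_{K}$ is carried by $\Sigma\cap K$. By Lemma \ref{l:jensen}, $\Sigma$ is covered by the sets
\[
\{x\in B(0,k):\Theta^{*}(\Delta u,x)\geq 1/k\},\qquad k\geq 1,
\]
and each has finite $\cH^{s}$-measure by \eqref{e:density}. So $\Sigma$ has $\sigma$-finite $\cH^{s}$-measure, and $\dim\mu_{K}\leq 2n-1$.

To see that $\Sigma$ is rectifiable, we use the following result.

\begin{theorem}[{\cite[Theorem 1.1(b)]{AHM16}}]\label{t:rect}
Let $\Omega\subsetneq\R^{s+1}$ be a domain with harmonic measure $\omega$, and let $F\subseteq\partial\Omega$ have finite $\cH^{s}$-measure. If $\cH^{s}|_{F}\ll\omega$, then $F$ is $s$-rectifiable.
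\end{theorem}

Let $S\subseteq\Sigma$ be a Borel set with $\cH^{s}(S)<\infty$ that lies in an open cube $W$ with sides parallel to the real coordinate axes. It is enough to show that $S$ is rectifiable. Choose a countable dense set $T\subseteq\R$ so that the hyperplanes $\{x_{i}=t\}$, for $1\leq i\leq 2n$ and $t\in T$, all meet $S$ in $\cH^{s}$-measure zero. Let $\Gamma$ be their union. Up to a null set, $S$ is a countable union of compact sets $F\subseteq S\setminus \Gamma$, so we need only consider one such $F$.

Let $W'$ be the concentric double of $W$ and $\Omega=W'\setminus F$. The set $\Gamma\cap W'$ is connected, dense in $W'$, and contained in $\Omega$. Hence $\Omega$ is connected and $F\subseteq\partial\Omega$. Let $\omega$ be its harmonic measure with pole in $W'\setminus\overline{W}$. By Lemma \ref{l:compare}, $\Theta^{*}(\omega,\cdot)>0$ on $F$ outside a polar set. Then \eqref{e:density} gives $\cH^{s}|_{F}\ll\omega$, and $F$ is rectifiable by Theorem \ref{t:rect}. This proves (a). The argument is local, so it applies to any $u$ as in Theorem \ref{t:hopf}.\\

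Now let $\Omega$ be as in (b). Let $W$ be a ball containing $K$, and let $\omega$ be harmonic measure for $\Omega$ with pole outside $\overline{W}$. By the maximum principle, $V_{K}=0$ on $\Omega^{c}$, so $u=0$ on $\Omega^{c}$ outside a polar set. By \eqref{e:adr} and Wiener's criterion, every point of $\partial\Omega$ is regular. Lemma \ref{l:compare} then shows that
\begin{equation}\label{e:inclusion}
\Sigma\cap K\subseteq \Sigma':=\{x\in\partial\Omega:\Theta^{*}(\omega,x)>0\}.
\end{equation}
Since $\mu_{K}$ need not be absolutely continuous with respect to $\omega$, a bound for $\dim\omega$ is not enough, and we have to estimate the dimension of all of $\Sigma'$.

Let $\sigma=\cH^{s}|_{\partial\Omega}$. The cubes below are Christ--David cubes of $\partial\Omega$. They are Borel sets $Q$ with a side length $\ell(Q)$ such that $\diam Q\leq 2\ell(Q)$ and $\sigma(Q)$ is comparable to $\ell(Q)^{s}$.

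\begin{lemma}[{\cite[Section 5]{Azz20}}]\label{l:azzam}
Assume \eqref{e:adr} and \eqref{e:nonflat}. There are $c,\lambda\in(0,1)$ depending only on $n$, $C_{1}$ and $\beta$, and finite partitions $\cD_{0},\cD_{1},\dots$ of $\partial\Omega$ into cubes, each refining the one before, with the following property. If $R\in\cD_{k}$, then the cubes $Q\in\cD_{k+1}$ contained in $R$ satisfy $c\ell(R)\leq\ell(Q)\leq\ell(R)/2$ and
\[
\sum_{Q}\omega(Q)^{\frac12}\sigma(Q)^{\frac12}\leq\lambda\,\omega(R)^{\frac12}\sigma(R)^{\frac12}.
\]
\end{lemma}

Let $\cD=\bigcup_{k}\cD_{k}$ and pick $\tau\in(0,1)$ with $c^{-\tau}\lambda<1$. By the lemma, the sums
\[
\sum_{Q\in\cD_{k}}\omega(Q)^{\frac12}\sigma(Q)^{\frac12}\ell(Q)^{-\tau}
\]
decrease by at least the factor $c^{-\tau}\lambda$ from each $k$ to the next. So if $\ve>0$ and $\mathscr{E}_{\ve}=\{Q\in\cD:\omega(Q)\geq\ve\sigma(Q)\}$, then
\[
\sum_{Q\in\mathscr{E}_{\ve}}\ell(Q)^{s-\tau}<\infty .
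\]
Let $\Sigma_{\ve}$ be the set of $x$ such that $\dist(x,Q)\leq\ell(Q)/c$ for infinitely many $Q\in\mathscr{E}_{\ve}$. The convergence of this series implies $\cH^{s-\tau}(\Sigma_{\ve})=0$.

Let $x\in\Sigma'$, so there is $t>0$ such that $\omega(B(x,r))\geq tr^{s}$ for arbitrarily small $r$. For small $r$, the maximal cubes in $\cD$ with $\ell(Q)\leq r$ partition $\partial\Omega$ and have $\ell(Q)\geq cr$. By \eqref{e:adr}, only boundedly many of them meet $B(x,r)$. Hence one of those lies in $\mathscr{E}_{\ve}$, where $\ve>0$ depends on $t$ but not on $r$. Thus $\Sigma'\subseteq\bigcup_{k\geq 1}\Sigma_{1/k}$, and $\cH^{s-\tau}(\Sigma')=0$. Together with \eqref{e:inclusion}, this proves (b). \qed

\section{Polynomial endomorphisms}\label{s:dyn}

Let $f:\bC^{n}\rightarrow\bC^{n}$ be a polynomial map of degree $q\geq 2$ that is {\it regular}, meaning that it extends holomorphically to $\mathbb{P}^{n}$. Let $K$ be the set of points with bounded orbit. We recall the following from \cite{BJ00,Sib99}. The function $V_{K}$ is continuous and $V_{K}\circ f=qV_{K}$. The measure $\mu_{K}$ is invariant and mixing, and $\mu_{K}(f(S))=q^{n}\mu_{K}(S)$ for every Borel set $S$ on which $f$ is injective.

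Let $\lambda_{1}\geq\dots\geq\lambda_{n}$ be the Lyapunov exponents of $\mu_{K}$. Bedford and Jonsson showed that $\sum\lambda_{i}\geq\frac{n+1}{2}\log q$, which gives $\lambda_{1}\geq\frac{n+1}{2n}\log q$. Theorem \ref{t:hopf} gives the following bound, which is attained by $(z_{1}^{q},\dots,z_{n}^{q})$.

\begin{corollary}
We have $\lambda_{1}\geq\log q$.
\end{corollary}

\begin{proof}
Recall that $\lambda_{1}=\lim_{k}\frac{1}{k}\int\log|(f^{k})'|\,d\mu_{K}$, where $|\cdot|$ is the operator norm. Suppose $\lambda_{1}<\log q$. After replacing $f$ with an iterate, we may assume $\int\log|f'|\,d\mu_{K}<\log q$. By monotone convergence, there are $\delta>0$ and $1<a<q$ so that
\[
\int\log h\,d\mu_{K}<\log a,\quad\mbox{ where }h(x)=\delta+\sup_{B(x,\delta)}|f'|.
\]
By the ergodic theorem, for $\mu_{K}$-almost every $x$ there is $C_{x}\geq 1$ such that $\prod_{i<k}h(f^{i}x)\leq C_{x}a^{k}$ for all $k$. If $|y-x|<\delta C_{x}^{-1}a^{-k}$, then by induction on $j\leq k$,
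\[
|f^{j}y-f^{j}x|\leq|y-x|\prod_{i<j}h(f^{i}x)<\delta .
\]
So $f^{k}y$ lies within $\delta$ of $K$, and $V_{K}(y)=q^{-k}V_{K}(f^{k}y)\leq C(f,\delta)q^{-k}$. Since $a<q$, we get $\Lambda V_{K}(x)=0$ for $\mu_{K}$-almost every $x$, contrary to Theorem \ref{t:hopf}.
\end{proof}

Binder and DeMarco also conjectured that the equilibrium measure of a holomorphic endomorphism of $\mathbb{P}^{n}$ of degree $q$ has dimension exactly
\begin{equation}\label{e:formula}
\frac{\log q}{\lambda_{1}}+\dots+\frac{\log q}{\lambda_{n}}.
\end{equation}
For $n=2$, Dupont proved that \eqref{e:formula} is a lower bound \cite{Dup11}. The following example, which is independent of the previous sections, shows that it is not an upper bound.

\begin{proposition}
Let $a=100$ and $f(z_{1},z_{2})=(z_{1}^{2}-a^{4},\,z_{2}^{2}-z_{1})$. Then
\[
\dim\mu_{K}\geq\frac{\log 4}{\log 3a}>\frac{3\log 2}{2\log a}\geq \frac{\log 2}{\lambda_{1}}+\frac{\log 2}{\lambda_{2}}.
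\]
\end{proposition}

\begin{proof}
The map $f$ is regular of degree $2$, and the middle inequality holds because $a>27$. On $K$ we have $|z_{1}|\leq 2a^{2}$, since otherwise $|z_{1}|$ would at least double at each step. For the same reason, $|z_{2}|\leq 2a$ on $K$. Applying these bounds to $f(z)$, we see that $K$ is contained in the union of the four bidiscs
\[
P_{\zeta}=\{|z_{1}-\zeta^{2}a^{2}|\leq 2,\;\;|z_{2}-\zeta a|\leq 3\},\qquad \zeta^{4}=1 .
\]
The matrix $f'$ is triangular, so the exponents are $\int\log|2z_{1}|\,d\mu_{K}\geq 2\log a$ and $\int\log|2z_{2}|\,d\mu_{K}\geq\log a$. This gives the last inequality.

Take two points in the same $P_{\zeta}$. Let $(h_{1},h_{2})$ be their difference and $(h_{1}',h_{2}')$ the difference of their images. Then
\[
h_{1}'=\alpha_{1}h_{1},\qquad h_{2}'=\alpha_{2}h_{2}-h_{1},
\]
where $|\alpha_{1}|\geq a^{2}$ and $0<|\alpha_{2}|\leq 2a+6$. In particular, $f$ is injective on $P_{\zeta}$. So the points of $K$ whose first $k$ iterates (starting from the zeroth) lie in prescribed bidiscs form a set of measure at most $4^{-k}$. Moreover, if $|h_{1}'|\leq 2a|h_{2}'|$, then
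\[
|h_{1}|\leq\frac{2}{a}|h_{2}'|\quad\mbox{ and }\quad |h_{2}|\geq\frac{1-2/a}{2a+6}|h_{2}'|\geq\frac{|h_{2}'|}{3a},
\]
and so $|h_{1}|\leq 2a|h_{2}|$ as well.

The difference of two points in distinct bidiscs has $|h_{2}|\geq\sqrt{2}a-6\geq 1$ and $|h_{1}|\leq 2a^{2}+4\leq 2a|h_{2}|$. By backward induction, two points of $K$ whose orbits first lie in distinct bidiscs at time $k$ are at distance at least $(3a)^{-k}$. Hence a Borel set of diameter less than $(3a)^{-k}$ has measure at most $4^{-k}$, and the first inequality follows from the mass distribution principle.
\end{proof}

\end{document}
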